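\documentclass[12pt,oneside,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tay}{Tay}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
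\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Locality of the Schr\"odinger Equation]{Locality of the Many-Electron Schr\"odinger Equation for Dilute Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a pointwise stability estimate for the ground state of the many-electron Schr\"odinger operator of a three-dimensional crystal, with point nuclei and the full Coulomb interaction. The crystal consists of helium atoms and may contain point and line defects. Its lattice constant must exceed a threshold that is independent of the number of atoms. Changing the nuclei in one cell then changes the electron density and the forces at distance $r$ by $O(r^{-3+\eta})$ for every $\eta>0$.

No spectral assumption is made: we also prove that the ground state is unique and has a gap, uniformly in the number of atoms. Further results include the decay of force constants and correlations, and a partition of the defect energy into local contributions. The proof combines a path expansion with a renormalisation group analysis of the electrostatic field.
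\end{abstract}

\maketitle

\section{Introduction}

Interatomic potentials, QM/MM schemes and linear scaling algorithms all assume that electrons respond locally when a nucleus is moved \cite{Kohn,Csanyi}. Proofs of this have been confined to approximate models. Nazar and Ortner \cite{NO} showed that the response decays exponentially in the Thomas--Fermi--von Weizs\"acker (TFW) model. They asked what remains true in models that contain the exchange and correlation of electrons as well as the long-range Coulomb potential. Locality is also known for tight binding models \cite{CO} and for the reduced Hartree--Fock model \cite{Levitt,CLT}. For the latter, Canc\`es, Levitt and Thomas \cite{CLT} proved that force constants decay exponentially at positive temperature and, assuming a band gap, like a dipole interaction $r^{-3}$ at zero temperature. None of these models contains exchange or correlation.

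The purpose of this article is to prove locality for the many-electron Schr\"odinger operator itself, in the regime of well-separated closed-shell atoms. Precise and more complete versions of the following statement are Theorems \ref{thm:gap} and \ref{thm:loc}.

\begin{theorem*}
Place helium nuclei in a periodic pattern with lattice constant $R$ on a torus of $N^3$ cubic cells $\Omega_j$, allowing point and line defects. There exist $R_0,g>0$, independent of $N$, such that for $R\ge R_0$ the neutral Coulomb Hamiltonian has a unique ground state and a spectral gap of at least $g$. If two such configurations $Y,Y'$ differ only in the cells $j'\in D'$, then their densities and energies satisfy
\[
 \int_{\Omega_j}|\rho_Y-\rho_{Y'}|+|\nabla_yE(Y)-\nabla_yE(Y')|
 \le C_\eta\sum_{j'\in D'}(1+|j-j'|)^{-3+\eta}
\]
for every $\eta>0$ and every common nucleus $y\in\Omega_j$, with $C_\eta$ independent of $N$.
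\end{theorem*}

It follows that the force on a nucleus is determined by its environment up to an algebraically small error (Corollary \ref{cor:env}), and that the energy of the defects is a sum of local site energies (Corollary \ref{cor:site}).

The main difficulty is that fluctuating atomic dipoles interact through a kernel of size $r^{-3}$. This is not summable in three dimensions, however large $R$ is, so the usual cluster expansions do not apply. Electrons can also leave their atoms, and the resulting charges interact through $r^{-1}$. We represent the long-range part of the interaction by a Gaussian field and integrate it out scale by scale. At each scale the polarisability of the crystal is absorbed into the covariance of the field. Charge conservation makes what is left smaller at the next scale.

Section \ref{sec:model} defines the model and Section \ref{sec:main} states the main results. Section \ref{sec:app} contains applications, Section \ref{sec:concl} discusses what is left open, and all proofs are given in Section \ref{sec:proofs}.

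\begin{remark}
We comment on related work and on the origin of the methods. For the Schr\"odinger operator of a crystal, the energy per volume is known to converge \cite{Fefferman,HLS}. The analysis of well-separated atoms in \cite{AS,Ana} requires a separation that grows with the number of atoms. The stability theorems for gapped lattice systems in \cite{Yarotsky,DS,LL,CMS} require summable interactions. To our knowledge, neither a uniform gap nor locality of forces has been proved before for the Coulomb Schr\"odinger operator of a bulk crystal.

Our expansion in space-time cells follows the pattern of \cite{KT,DFF,Yarotsky}. The multiscale analysis descends from the treatment of the classical dipole gas by Gaw\c{e}dzki and Kupiainen \cite{GK}, Brydges and Yau \cite{BY}, and Dimock and Hurd \cite{DH}. From these works we take polymer activities, analytic norms and the running covariance. Defining large field weights by Gaussian integration is an idea of \cite{ABKM}. These results do not apply here, because our field is white noise in imaginary time and time cannot be rescaled without losing the gap. We therefore never coarsen the polymers and only increase the distance at which they exclude each other.
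\end{remark}

\section{The Schr\"odinger Model}\label{sec:model}

Let $R>0$, let $N\ge5$ be an integer, and put $\Lambda=(\Z/N\Z)^3$. We write $|j-j'|$ for the periodic maximum distance on $\Lambda$. The torus $\T=\R^3/(RN\Z)^3$ is the union of the cells $\Omega_j=R(j+[-\frac12,\frac12)^3)$, $j\in\Lambda$. The periodic Coulomb potential $G$ is the solution of $-\Delta G=4\pi(\delta_0-|\T|^{-1})$ with mean zero. For a set $Y\subset\T$ of $M\geq1$ nuclei of charge two, the Hamiltonian of $n$ electrons is
\[
 H_n(Y)=-\frac12\sum_{i=1}^n\Delta_{x_i}+\sum_{i<i'}G(x_i-x_{i'})
 -2\sum_{i=1}^n\sum_{y\in Y}G(x_i-y)+4\sum_{\{y,y'\}\subset Y}G(y-y'),
\]
acting on $\bigwedge^nL^2(\T;\mathbb C^2)$. Its lowest eigenvalue is $E_n(Y)$, and $E(Y)=E_{2M}(Y)$ is the Born--Oppenheimer energy of the neutral system.

If $E(Y)$ is simple, we denote the density of the ground state by $\rho_Y$ and its expectation by $\langle\cdot\rangle_Y$. In this case $E$ is smooth in the nuclear positions near $Y$. Indeed, a change of variables that moves the nuclei back turns $H_{2M}$ into a smooth family of operators with fixed domain \cite{Hunziker}.

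We now describe the nuclear configurations. Fix $s\in(0,\frac1{32}]$ and $n_D\ge1$.

\begin{definition}
A \emph{motif} is a finite, possibly empty, set $S\subset\R^3$ such that the open balls $B_{16s}(y)$, $y\in S$, are disjoint and contained in $(-\frac12,\frac12)^3$.

A set $D\subset\Lambda$ is \emph{thin} if, for all $1\le\ell\le\ell'$, its intersection with any ball of radius $\ell'$ can be covered by at most $n_D\ell'/\ell$ balls of radius $\ell$.

Given a motif $S$ and a thin set $D$, the class $\cY(S,D)$ consists of all nonempty configurations $Y=\bigcup_{j\in\Lambda}R(j+S_j)$, where each $S_j$ is a motif and $S_j=S$ for $j\notin D$.
\end{definition}

For small $s$ this covers the simple cubic, bcc and fcc lattices, and any other pattern with a cubic period cell. No point group symmetry is required. The cells in $D$ may contain vacancies, interstitials and displaced nuclei. A union of a bounded number of points and coordinate lines is thin, so the number of defects may grow with $N$.

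Finally, let $\mathcal F_j$ be the fermionic Fock space over $L^2(\Omega_j;\mathbb C^2)$. An \emph{observable in $\Omega_j$} is a bounded operator on $\mathcal F_j$ that commutes with the particle number.

\section{Main Results}\label{sec:main}

\subsection{Uniform spectral gap}
Our first result shows that a dilute helium crystal is an insulator.

\begin{theorem}\label{thm:gap}
There exist $R_0,g>0$, depending only on $s$ and $n_D$, such that for all $R\ge R_0$, $N\ge5$ and $Y\in\cY(S,D)$ the eigenvalue $E(Y)$ is simple and the rest of the spectrum of $H_{2M}(Y)$ lies in $[E(Y)+g,\infty)$. Moreover,
\begin{equation}\label{eq:chargegap}
 E_{2M+1}(Y)+E_{2M-1}(Y)-2E_{2M}(Y)\ge g .
\end{equation}
\end{theorem}

\subsection{Pointwise stability and locality}
The main result is the counterpart of the stability estimate of \cite{NO}.

\begin{theorem}\label{thm:loc}
For every $\eta\in(0,1)$ there exists $C=C(\eta,s,n_D)$ such that the following holds for all $R\ge R_0$ and $N\ge5$.
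\begin{enumerate}
\item If $Y,Y'\in\cY(S,D)$ differ only in the cells $j'\in D'$, then for all $j\in\Lambda$
\begin{equation}\label{eq:stab}
 \int_{\Omega_j}|\rho_Y-\rho_{Y'}|
 +\sum_{y\in Y\cap Y'\cap\Omega_j}|\nabla_yE(Y)-\nabla_yE(Y')|
 \le C\sum_{j'\in D'}(1+|j-j'|)^{-3+\eta}.
\end{equation}
\item Let $j_1\ne j_2$. If $Y^{10},Y^{01},Y^{11}\in\cY(S,D)$ arise from $Y^{00}\in\cY(S,D)$ by a change in the cell $j_1$, a change in the cell $j_2$, and both changes, then
\begin{equation}\label{eq:second}
 |E(Y^{11})-E(Y^{10})-E(Y^{01})+E(Y^{00})|\le C|j_1-j_2|^{-3+\eta}.
\end{equation}
\item For distinct nuclei $y_1\in\Omega_{j_1}$, $y_2\in\Omega_{j_2}$ of $Y\in\cY(S,D)$,
\begin{equation}\label{eq:ifc}
 |\nabla_{y_1}\nabla_{y_2}E(Y)|\le C(1+|j_1-j_2|)^{-3+\eta}.
\end{equation}
\item For $Y\in\cY(S,D)$ and observables $A_i$ in $\Omega_{j_i}$, $j_1\neq j_2$,
\begin{equation}\label{eq:corr}
 |\langle A_1A_2\rangle_Y-\langle A_1\rangle_Y\langle A_2\rangle_Y|
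 \le C\|A_1\|\|A_2\|\,|j_1-j_2|^{-3+\eta}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The exponent $3$ is that of a dipole field, and it is the exponent found in \cite{CLT} for reduced Hartree--Fock insulators. We expect that it cannot be improved in general, but we do not prove a lower bound.
\end{remark}

\section{Applications}\label{sec:app}
In this section $R\ge R_0$, $\eta\in(0,1)$ and $C=C(\eta,s,n_D)$.

\subsection{Locality of forces and of the charge response}
Hybrid schemes compute the force on a nucleus from a finite part of its environment \cite{Csanyi}. The next result bounds the error made by ignoring distant defects.

\begin{corollary}\label{cor:env}
If $Y,Y'\in\cY(S,D)$ agree in all cells within distance $r\ge1$ of $j$, then the left-hand side of \eqref{eq:stab} is at most $Cr^{-2+\eta}$. If in addition they differ in at most $n$ cells, it is at most $Cnr^{-3+\eta}$.
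\end{corollary}

\subsection{Energy locality}
Let $S\ne\emptyset$ and let $Y^{\rm per}$ be the perfect crystal with motif $S$.

\begin{corollary}\label{cor:site}
There exist site energies $\mathcal E_j:\cY(S,D)\to\R$, $j\in D$, such that
\[
 E(Y)-E(Y^{\rm per})=\sum_{j\in D}\mathcal E_j(Y),\qquad
 |\mathcal E_j(Y)-\mathcal E_j(Y')|\le Cr^{-2+\eta}
\]
whenever $Y,Y'$ agree in all cells within distance $r\ge1$ of $j$.
\end{corollary}

\section{Conclusion and Outlook}\label{sec:concl}
Theorems \ref{thm:gap} and \ref{thm:loc} show that locality survives when exchange, correlation and the Coulomb interaction are all treated exactly. The decay we obtain is algebraic.

The result has three limitations. The threshold $R_0$ is not explicit, and we make no claim at the density of solid helium. We treat helium because its ground state is also the lowest state without any symmetry constraint, which allows us to discard fermionic signs in the estimates for rare events. Heavier closed-shell atoms would need a version of Lemma \ref{lem:slab} that retains the Pauli principle. Finally, we need a periodic reference configuration, whereas \cite{NO} does not. We expect that some such assumption is necessary, since the small permanent dipoles of a general arrangement can add up to a potential difference larger than the gap.

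A natural next step is to identify the leading term in \eqref{eq:ifc} with the interaction of Born effective charges in a dielectric, as was done in \cite{CLT} for the mean-field model.

\section{Proofs}\label{sec:proofs}
Section \ref{sec:polymers} states a result on polymer gases coupled to a Gaussian field, Theorem \ref{thm:ir}, which is proved in Section \ref{sec:rg}. Section \ref{sec:paths} brings the Schr\"odinger operator into this form. The results of Sections \ref{sec:main} and \ref{sec:app} are proved in Sections \ref{sec:final} and \ref{sec:proofapp}.

We fix a radial $\varrho\in C_c^\infty(B_s(0))$ with $\varrho\ge0$, $\hat\varrho\ge0$ and $\hat\varrho(0)=\int\varrho=1$, for instance a convolution square. Constants $C$ depend only on $s$ and $\varrho$ unless indicated by a subscript. Constants $C_N$ may depend on everything except the number $\beta$ of time steps introduced next.

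\subsection{Polymer activities}\label{sec:polymers}
Let $\fh$ be a real separable Hilbert space and $\sfc\ge0$ an operator on $\fh$ of trace one. No constant in Sections \ref{sec:polymers} and \ref{sec:rg} depends on $\fh$ or $\sfc$. Let $\beta\ge4$ be even and $\Z_\beta=\Z/\beta\Z$. A \emph{field} is a family $\phi=(\phi_t)_{t\in\Z_\beta}$ with $\phi_t\in H^6(\R^3/N\Z^3;\fh)$. The letters $\phi,\zeta$ denote real fields and $\psi,f$ complex ones.

We write $\E_\Gamma$ for the centred Gaussian expectation with covariance $\Gamma$. All covariances have kernels $N^{-3}\sum_pe^{ip\cdot x}\Gamma(p)$, $p\in\frac{2\pi}N\Z^3$, and we identify them with their symbols. The basic one is diagonal in time:
\[
 \cC_0(p)=\hat\varrho(p)|p|^{-2}\sfc\quad(p\ne0),\qquad \cC_0(0)=0 .
\]

Given a large integer $L$ and a small $\kappa>0$, set $\ell_0=1$, $a_0=15$ and
\begin{gather*}
 L_k=L^{k+1},\qquad \ell_{k+1}=L_k\ell_k,\qquad \delta_k=(k+1)^{-2},\qquad a_{k+1}=a_k-6\delta_k,\\
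 \kappa_k=\kappa\delta_k,\qquad h_k=\kappa_k^{-1/2}\ell_k^{-3/2}.
\end{gather*}
Then $a_k\ge5$, $h_{k+1}\le2L_k^{-3/2}h_k$, and
\begin{equation}\label{eq:subpower}
 \sup_kL_k^n\ell_k^{-\eta}<\infty\qquad\text{for all }n,\eta>0 .
\end{equation}
Let $k_*$ be the largest $k$ with $\ell_k<N/4$.

A \emph{site} is a point $\xi=(j,t)\in\Lambda\times\Z_\beta$. We identify it with the closed unit cube centred at $j$, placed at time $t$. A \emph{polymer} $X$ is any nonempty set of sites. We write $X_t$ for its slice at time $t$, and $d(X)$, $\tau(X)$ for the diameters of its projections to $\Lambda$ and $\Z_\beta$. We say that $X$ \emph{visits} a subset of $\Lambda$ if its projection meets that subset. Two polymers \emph{$k$-touch} if they contain sites $(j,t)$, $(j',t)$ with $|j-j'|\le5\ell_k$. Otherwise they are \emph{$k$-apart}.

\subsubsection*{Large field weights}
Let $X^{(k)}_t$ be the union of the cubes of side $4\ell_k$ centred at the sites of $X_t$, and put
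\[
 \Sigma_k(X,\phi)=\sum_t\sum_{1\le|\alpha|\le6}\ell_k^{2|\alpha|-2}\int_{X^{(k)}_t}|\partial^\alpha\phi_t|^2 .
\]
Fix a smooth radial $0\le\chi\le1$ with $\chi(p)=1$ for $|p|\le\frac12$ and $\chi(p)=0$ for $|p|\ge1$. Let $\chi_0=1$ and $\chi_k=\chi(\ell_k\,\cdot)$ for $k\ge1$. There is a constant $C_0$, independent of $k$ and $L$, such that
\begin{equation}\label{eq:bargamma}
 \bar\Gamma_k(p):=C_0\,\hat\varrho(\ell_kp)\frac{1-\hat\varrho(\ell_{k+1}p)}{|p|^2}\,\sfc\ \ge\ 2\chi_k(1-\chi_{k+1})\,\cC_0(p).
\end{equation}
We define $\bar\Gamma_k(0)$ by continuity. By Newton's theorem the kernel of $\bar\Gamma_k$ vanishes at distances larger than $\ell_{k+1}$. Define quadratic forms by $Q_0=\kappa_0\Sigma_0$ and
\[
 Q_k^\sharp(X,\phi)=\sup_\omega\Big(Q_k(X,\phi+\bar\Gamma_k^{1/2}\omega)-\tfrac12\|\omega\|_{L^2}^2\Big),\qquad
 Q_{k+1}=Q_k^\sharp+\kappa_{k+1}\Sigma_{k+1}.
\]
They are nonnegative and increasing in $X$. Both $Q_k(X,\cdot)$ and $Q_k^\sharp(X,\cdot)$ depend only on the field in $X^{(k)}$.

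\begin{lemma}\label{lem:reg}
There exists $\kappa>0$ such that for all $L\ge2$ and $k\le k_*$ these forms are finite and
\begin{equation}\label{eq:reg}
 \E_{\bar\Gamma_k}e^{Q_k(X,\phi+\zeta)}=c_k(X)e^{Q_k^\sharp(X,\phi)},\qquad c_k(X)\le e^{\delta_k|X|}.
\end{equation}
Moreover, $Q_k^\sharp$ and $Q_{k+1}$ are additive over polymers that are $(k+1)$-apart.
\end{lemma}

\begin{proof}
We have
\[
 (1+\ell_i|p|)^{10}|p|^2\sum_{n\ge i}\|\bar\Gamma_n(p)\|
 \le C\sum_n\frac{\min(1,\ell_{n+1}^2|p|^2)}{1+\ell_n|p|}\le C .
\]
By Plancherel and Cauchy--Schwarz this gives
\begin{equation}\label{eq:orth}
 \Sigma_i\Big(X,\sum_{n\ge i}\bar\Gamma_n^{1/2}\omega_n\Big)\le C\sum_n\|\omega_n\|^2 .
\end{equation}
Unwinding the recursion and using \eqref{eq:orth}, we find for small $\kappa$
\[
 Q_k(X,\phi)=\sup_{\omega}\Big(\sum_{i\le k}\kappa_i\Sigma_i\Big(X,\phi+\sum_{i\le n<k}\bar\Gamma_n^{1/2}\omega_n\Big)-\frac12\sum_{n<k}\|\omega_n\|^2\Big)\le2\sum_{i\le k}\kappa_i\Sigma_i(X,\phi).
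\]
By \eqref{eq:orth} again, the eigenvalues $q_n$ of $\omega\mapsto Q_k(X,\bar\Gamma_k^{1/2}\omega)$ are at most $\frac14$. Completing the square gives the identity in \eqref{eq:reg}, with
\[
 \log c_k(X)=-\tfrac12\sum_n\log(1-2q_n)\le2\,\E_{\bar\Gamma_k}Q_k(X,\zeta)
 \le C|X|\sum_{i\le k}\kappa_i\ell_i^3\ell_k^{-3}\le C\kappa_k|X| .
\]
Additivity follows by induction from \eqref{eq:reg}. Indeed, under $\E_{\bar\Gamma_k}$ the restrictions of $\zeta$ to the sets $X^{(k)}$ of $(k+1)$-apart polymers are independent.
\end{proof}

\subsubsection*{Norms}
We fix this $\kappa$. Let $h_k\|f\|_{k,X}$ be the supremum, over all $t$ and all points $x\ne x'$ in the cubes of $X_t$, of
\[
 \ell_k^{-1}|f_t(x)|,\qquad |f_t(x)-f_t(x')|/|x-x'|,\qquad |\partial^\alpha f_t(x)|\quad(1\le|\alpha|\le4).
\]
For $L\geq64$ we have $\|f\|_{k,X}\le\frac14\|f\|_{k+1,X}$. An \emph{activity at scale $k$} is a family of holomorphic functions $K(X,\cdot)$ on $\{\|\im\psi\|_{k,X}<1\}$ such that $K(X,\psi)$ depends only on $\psi|_X$. For such $K$, and for nonnegative functions $b$ of polymers, set
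\begin{align*}
 |K|_k(X)&=\sup\big\{e^{-Q_k(X,\phi)}|K(X,\phi+f)|:\ \phi\text{ real},\ \|f\|_{k,X}<1\big\},\\
 \|b\|_{k,a}&=\max_\xi\sum_{X\ k\text{-touching }\{\xi\}}b(X)\,(1+d(X)/\ell_k)^{10}e^{a(|X|+\tau(X))},
\end{align*}
and $\|K\|_k=\big\||K|_k\big\|_{k,a_k}$. The norm $\|\cdot\|_0$ does not depend on $L$. Covering a large cube by small ones gives
\begin{equation}\label{eq:cover}
 \|b\|_{k+1,a}\le CL_k^3\|b\|_{k,a}.
\end{equation}
Define
\[
 \Xi_k(K,\phi)=\sum_{\{X_i\}}\prod_iK(X_i,\phi),\qquad \cZ(K)=\E_{\cC_0}\Xi_0(K,\phi),
\]
where the sum runs over all families of pairwise $k$-apart polymers, including the empty family.

We call $K$ \emph{neutral} if $K(X,\psi)$ is unchanged when a constant is added to each $\psi_t$. We call it \emph{periodic} if it is invariant under translations by $\Lambda$, and \emph{symmetric} if $\overline{K(X,\phi)}=K(X,-\phi)$. A map on activities is \emph{local} if its value at $X$ depends only on the values of its arguments at subsets of $X$.

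\begin{theorem}\label{thm:ir}
There exists $\eps=\eps(s,n_D)>0$ with the following property. Let $K^0$ be neutral, periodic and symmetric with $\|K^0\|_0\le\eps$, and let $D$ be thin. Let $\mathcal K$ be the set of neutral $K$ with $\|K\|_0\le\eps$ that agree with $K^0$ on polymers not visiting $D$.
\begin{enumerate}
\item There exist $c>0$ and a local holomorphic map $K\mapsto(\Phi(X;K))_X$, defined for all activities within distance $1/C_N$ of $\mathcal K$, such that
\[
 \cZ(K)=c\,\exp\sum_X\Phi(X;K),\qquad \max_\xi\sum_{X\ni\xi}e^{\tau(X)}|\Phi(X;K)|\le C_N .
\]
\item Let $K^{\nu_1\nu_2}\in\mathcal K$ for $\nu_1,\nu_2\in\{0,1\}$, and suppose that $K^{\nu_1\nu_2}(X)$ is independent of $\nu_i$ unless $X$ visits $j_i$. Then for every $\eta>0$
\[
 \max_\xi\sum_{X\ni\xi}\Big|\sum_{\nu_1,\nu_2}(-1)^{\nu_1+\nu_2}\Phi(X;K^{\nu_1\nu_2})\Big|\le C_{\eta,n_D}(1+|j_1-j_2|)^{-3+\eta}.
\]
\end{enumerate}
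\end{theorem}

\subsection{Proof of the multiscale estimates}\label{sec:rg}
Throughout, $k\le k_*$ and $L$ is large. The letter $m$ denotes an absolute exponent, which is enlarged finitely many times. Factors such as $C\delta_k^{-3}$ are absorbed in powers of $L_k$.

\subsubsection*{Covariances}
We shall construct entire functions $\Pi_i(p)$, $i\ge1$, whose values are matrices $(\Pi_{i,tt'})$ of bounded operators on the complexification of $\fh$. They define real symmetric Fourier multipliers on the torus and satisfy
\begin{equation}\label{eq:Pi}
 \max_t\sum_{t'}e^{a_i|t-t'|}\|\Pi_{i,tt'}(p)\|\le2^{-i-1}|p|^2\qquad\text{for }p\in\mathbb C^3,\ |p|\le3/\ell_i .
\end{equation}
Given $\Pi_1,\dots,\Pi_k$, put $\cC_k(0)=0$ and
\[
 \cC_k(p)=\chi_k\frac{\hat\varrho}{|p|^2}\,\sfc^{1/2}\Big(1+\frac{\hat\varrho}{|p|^2}\sum_{i=1}^k\chi_i\Pi_i\Big)^{-1}\sfc^{1/2},\qquad
 \Gamma_k=(1-\chi_{k+1})\cC_k .
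\]
By \eqref{eq:Pi} and \eqref{eq:bargamma}, $0\le\Gamma_k\le\bar\Gamma_k$. Also $\Gamma_{k_*}=\cC_{k_*}$ on the torus, since $\chi_{k_*+1}$ vanishes at all nonzero $p\in\frac{2\pi}N\Z^3$.

Partition $\Lambda$ into boxes with sides between $\ell/3$ and $\ell$, where $\ell=\min(\ell_{k+1},N)$. A \emph{block} $B$ is such a box at a single time $t_B$, and $B^+$ is its spatial $\ell$-neighbourhood. We write $\langle B,B'\rangle=1+\operatorname{dist}(B,B')/\ell_{k+1}$, using the spatial distance.

\begin{lemma}\label{lem:cov}
We have $\Gamma_k=\sum_{B,B'}\sum_n\lambda_n^{BB'}f_n\otimes f_n'$, where $f_n,f_n'$ depend on $B,B'$, are supported in $B^+,B'^+$, have $\|\cdot\|_{k,X}\le1$ for every $X$, and
\[
 \sum_n|\lambda_n^{BB'}|\le L_k^m\langle B,B'\rangle^{-22}e^{-a_k|t_B-t_{B'}|}.
\]
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:Pi} is a Banach algebra norm. By Cauchy's estimate and a Neumann series, the trace norm of $\partial_p^\alpha\Gamma_{k,tt'}(p)$ is at most
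\[
 C_{\alpha,n}|p|^{-2-|\alpha|}(1+\ell_k|p|)^{-n}e^{-a_k|t-t'|}
\]
for every $n$. It vanishes for $|p|\le1/(2\ell_{k+1})$. Integration by parts and Poisson summation therefore bound the trace norm of the $\alpha$th derivative of the kernel by
\[
 C_\alpha L_k^3\,\ell_k^{-1-|\alpha|}(1+|x|/\ell_{k+1})^{-22}e^{-a_k|t-t'|}.
\]
Localise the kernel in both variables by a smooth partition of unity adapted to the blocks. Expand each piece in a Fourier series on a box of size comparable to $\ell$, multiplied by a cutoff, and expand each coefficient in its singular vectors. Normalising the resulting functions in $\|\cdot\|_{k,X}$ produces the factor $(h_k\ell_k)^{-2}$ and a fixed power of the Fourier index. Since $\ell_k^{-1}(h_k\ell_k)^{-2}=\kappa_k\le1$, the claim follows.
\end{proof}

\subsubsection*{Sums over trees}
For polymers $X,X'$ let
\[
 \gamma(X,X')=\sum_{B\cap X\ne\emptyset}\ \sum_{B'\cap X'\ne\emptyset}\langle B,B'\rangle^{-14}e^{-(a_k-\delta_k)|t_B-t_{B'}|}.
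\]
If $X,X'$ $(k+1)$-touch, then $\gamma(X,X')\ge1/C$. For $b\ge0$ define
\[
 b_n(X)=\frac1{n!}\sum_{X_1\cup\dots\cup X_n=X}\ \sum_{\mathfrak t}\ \prod_{ii'\in\mathfrak t}\gamma(X_i,X_{i'})\prod_{i=1}^nb(X_i),
\]
where $\mathfrak t$ runs over the trees on $\{1,\dots,n\}$.

\begin{lemma}\label{lem:tree}
If $0\le a\le a_k-2\delta_k$, then $\|b_n\|_{k+1,a}\le\big(C\delta_k^{-3}\|b\|_{k+1,a+\delta_k}\big)^n$.
\end{lemma}

\begin{proof}
Let $n\geq2$. Fix a tree with degrees $d_i$ and a pair of blocks for each line. The weight of $X$ in the norm is at most the product of the weights of the $X_i$, times $C\langle B,B'\rangle^{10}e^{a|t_B-t_{B'}|}$ for each line. One of the $X_i$ touches the given site. We take it as the root, at the cost of a factor $n$, and sum from the leaves.

For each line, the sum over the outer polymer meeting $B'$ gives a norm of $b$, and the sum over $B'$ gives $C/\delta_k$. The choices of the inner blocks give at most $|X_i|^{d_i}\le d_i!\,\delta_k^{-d_i}e^{\delta_k|X_i|}$ at vertex $i$. There are $(n-2)!/\prod(d_i-1)!$ trees with given degrees, so $\sum_{\mathfrak t}\prod d_i!\le C^n(n-2)!$. This proves the claim.
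\end{proof}

\subsubsection*{One step}
Put $K^\sharp(X,\psi)=\E_{\Gamma_k}K(X,\psi+\zeta)$. Since $e^{Q_k}$ is convex and $\Gamma_k\le\bar\Gamma_k$, Jensen's inequality and \eqref{eq:reg} give
\begin{equation}\label{eq:sharp}
 |K^\sharp(X,\phi+f)|\le e^{\delta_k|X|}|K|_k(X)\,e^{Q_k^\sharp(X,\phi)}\qquad\text{for }\|f\|_{k,X}<1 .
\end{equation}
For an activity $F$ at scale $k+1$, let $b_F(X)$ be the least constant such that
\[
 |F(X,\phi+f)|\le b_F(X)\big(1+\kappa_{k+1}\Sigma_{k+1}(X,\phi)\big)\qquad\text{for }\|f\|_{k+1,X}<1,
\]
and put $[F]_k=\|b_F\|_{k+1,a_k-4\delta_k}$. Note that $\|F\|_{k+1}\le[F]_k$.

\begin{proposition}\label{prop:step}
On the ball $\|K\|_k+[F]_k<L_k^{-m}$ there is a local holomorphic map $\cN_k(K,F)$, vanishing to second order at $0$, such that $\|\cN_k\|_{k+1}\le1$ and
\begin{equation}\label{eq:step}
 \E_{\Gamma_k}\Xi_k(K,\phi+\zeta)=e^{\sum_XF(X,\phi)}\,\Xi_{k+1}\big(K^\sharp-F+\cN_k(K,F),\phi\big).
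\end{equation}
If $K$ and $F$ are neutral, periodic or symmetric, then so is $\cN_k(K,F)$.

For $k=k_*$ there is a local holomorphic map $\Psi$ on the ball $\|K\|_k<L_k^{-m}$ such that $\big\||\Psi|\big\|_{k+1,1}\le1$ and $\E_{\cC_k}\Xi_k(K,\phi)=\exp\sum_X\Psi(X;K)$.
\end{proposition}

\begin{proof}
Write $a=a_k$ and $\delta=\delta_k$. A family of polymers is called connected if its $(k+1)$-touching graph is connected.

\emph{Step 1. Merging.} Let $K^{\rm I}(X)$ be the sum of $\prod K(X_i)$ over connected families of pairwise $k$-apart polymers with union $X$. Then $\Xi_k(K)=\Xi_{k+1}(K^{\rm I})$. A connected family has a spanning tree and $Q_k$ is additive. Hence $|K^{\rm I}|_k\le\sum_nC^nb_n$ with $b=|K|_k$.

\emph{Step 2. Integration.} Let $K^{\rm II}(X,\psi)$ be the sum, over families of pairwise $(k+1)$-apart polymers with union $X$, of the joint cumulant of the variables $K^{\rm I}(X_i,\psi+\zeta)$ under $\E_{\Gamma_k}$. Expressing moments by cumulants gives $\E_{\Gamma_k}\Xi_{k+1}(K^{\rm I},\phi+\zeta)=\Xi_{k+1}(K^{\rm II},\phi)$. By the forest formula \cite{BK,AR}, the cumulant equals
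\begin{equation}\label{eq:forest}
 \sum_{\mathfrak t}\int\mu_{\mathfrak t}(dw)\ \E_{w\otimes\Gamma_k}\prod_{ii'\in\mathfrak t}\langle\rD_{\zeta_i},\Gamma_k\rD_{\zeta_{i'}}\rangle\prod_iK^{\rm I}(X_i,\psi+\zeta_i).
\end{equation}
Here $\mu_{\mathfrak t}$ is a probability measure on positive semidefinite matrices $w$ with unit diagonal, and $\zeta_i,\zeta_{i'}$ have covariance $w_{ii'}\Gamma_k$. The formula extends from finite dimensions by approximation, the bounds below providing domination.

Let $\psi=\phi+f$ with $\|f\|_{k+1,X}<1$, so that $\|f\|_{k,X}<\frac14$. Insert Lemma \ref{lem:cov} on each line and let $n_B$ be the number of line ends at $B$. A line end contributes only if $B^+$ meets the polymer on which it acts, and $B^+$ meets at most one $X_i$. The sets $B^+$ have bounded overlap. We may therefore apply Cauchy's estimate with radius $1/(Cn_B)$ in each direction attached to $B$. This bounds the derivatives in \eqref{eq:forest} by
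\[
 C^n\prod_Bn_B^{n_B}\prod_i|K^{\rm I}|_k(X_i)\,e^{Q_k(X_i,\phi+\zeta_i)}.
\]
The lines leaving $B$ end at distinct polymers, hence at distinct blocks $B'$. With $\theta(B,B')=\langle B,B'\rangle^{-4}e^{-\delta|t_B-t_{B'}|/2}$, the inequality of arithmetic and geometric means gives
\[
 n_B^{n_B}\prod_{\text{lines at }B}\theta(B,B')\le\Big(\sum_{B'}\theta(B,B')\Big)^{n_B}\le(C/\delta)^{n_B}.
\]
Each line supplies the two factors $\theta$ that are needed, and what remains sums to at most $L_k^m\gamma(X_i,X_{i'})$.

By Jensen's inequality we may replace $w\otimes\Gamma_k$ by the larger covariance $w\otimes\bar\Gamma_k$. The factors $e^{Q_k(X_i,\phi+\zeta_i)}$ then become independent. Lemma \ref{lem:reg} yields
\[
 |K^{\rm II}(X,\phi+f)|\le b^{\rm II}(X)e^{Q_k^\sharp(X,\phi)},\qquad b^{\rm II}=\sum_nL_k^{mn}b_n,\quad b(X)=e^{\delta|X|}|K^{\rm I}|_k(X).
\]

\emph{Step 3. Extraction.} Expanding the exponential and grouping connected families gives $e^{-\sum F}\,\Xi_{k+1}(K^{\rm II})=\Xi_{k+1}(K')$, where
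\[
 K'(X)=\sum_{n_1+n_2\ge1}\frac{(-1)^{n_2}}{n_1!\,n_2!}\sum\ \prod_{i=1}^{n_1}K^{\rm II}(X_i)\prod_{i=1}^{n_2}F(X_i').
\]
The inner sum runs over connected sequences with union $X$ in which the $X_i$ are pairwise $(k+1)$-apart. The weights of the factors $K^{\rm II}$ multiply to at most $e^{Q_k^\sharp(X,\phi)}$.

To treat the factors $F$, let $\sigma_B$ be the contribution of the block $B$ to $\kappa_{k+1}\Sigma_{k+1}(X,\phi)$. Then $1+\kappa_{k+1}\Sigma_{k+1}(X_i',\phi)\le\sum_B(1+\sigma_B)$, summed over the at most $C|X_i'|$ blocks that meet $X_i'^{(k+1)}$. Multiply out, and consider a term in which the block $B$ is chosen $n_B$ times. It satisfies
\[
 \prod_B(1+\sigma_B)^{n_B}\le e^{n_2}e^{\kappa_{k+1}\Sigma_{k+1}(X,\phi)}\prod_Bn_B! .
\]
The polymers that choose $B$ pairwise $(k+1)$-touch. If $n_B\geq1$, they form a clique with $n_B^{n_B-2}\ge n_B!/2$ spanning trees. Each choice of spanning trees in these disjoint cliques extends to a spanning tree of the touching graph, and distinct choices have distinct extensions. So $\prod n_B!$ is at most $2^{n_2}$ times the number of spanning trees. It follows that $|K'|_{k+1}\le\sum_nC^nb_n$ with $b(X)=b^{\rm II}(X)+|X|b_F(X)$.

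\emph{Step 4. Summation.} Apply \eqref{eq:cover}, and then Lemma \ref{lem:tree} to Steps 1, 2 and 3 with the parameters $a-2\delta$, $a-4\delta$ and $a-6\delta=a_{k+1}$. Thus $K'$ is a power series in $(K,F)$. After enlarging $m$, the norms of its terms sum to at most $L_k^{-1}$ on the stated ball. The linear term is $K^\sharp-F$, and we let $\cN_k$ be the rest. Blocks entered only the estimates, so locality and the three symmetries are clear from the formulae.

For $k=k_*$ take $F=0$ and $\phi=0$. The Mayer series of $\log\Xi_{k+1}(K',0)$ has Ursell coefficients bounded by the number of spanning trees of the touching graph \cite{Brydges}. Let $\Psi(X;K)$ collect the terms with union $X$, and apply Lemma \ref{lem:tree} once more.
\end{proof}

\subsubsection*{Linear estimates}
Let $k<k_*$ and call $X$ \emph{small} if $d(X)\le\ell_{k+1}$. For $n\in\{0,2\}$ and small $X$, let $\Tay_nK(X)$ be the Taylor polynomial of degree $n$ of $K^\sharp(X,\cdot)$ at $0$. Put $\Tay_nK(X)=0$ for all other $X$. By \eqref{eq:sharp} and \eqref{eq:cover}, every activity satisfies
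\begin{equation}\label{eq:crude}
 \|K^\sharp\|_{k+1}+[\Tay_0K]_k\le CL_k^3\|K\|_k .
\end{equation}

\begin{lemma}\label{lem:lin}
Let $K$ be neutral.
\begin{enumerate}
\item If $K$ vanishes on small polymers, then $\|K^\sharp\|_{k+1}\le CL_k^{-7}\|K\|_k$.
\item $[\Tay_2K]_k\le CL_k^3\|K\|_k$ and $\|K^\sharp-\Tay_2K\|_{k+1}\le CL_k^{-3/2}\|K\|_k$.
\item If $K$ vanishes on polymers not visiting $D'$, then
\[
 \|K^\sharp-\Tay_0K\|_{k+1}\le C\Theta\,\delta_k^{-1}L_k^{-3/2}\|K\|_k,
\]
where $\Theta=1$ if $D'$ is a point and $\Theta=n_DL_k$ if $D'$ is thin.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d(X)>\ell_{k+1}$, then $1+d(X)/\ell_{k+1}\le2L_k^{-1}(1+d(X)/\ell_k)$. Together with \eqref{eq:sharp} and the covering behind \eqref{eq:cover}, this proves (1). It also disposes of these polymers in (2) and (3).

Let $X$ be small and $\psi=\phi+f$ with $\|f\|_{k+1,X}<1$. Choose a site centre $x_t$ in each nonempty $X_t$ and put $\tilde\psi_t=\psi_t-\psi_t(x_t)$. The cube of side $4\ell_{k+1}<N$ centred at $x_t$ contains $X_t$. On this cube Sobolev's inequality gives $|\partial^\alpha\phi_t|^2\le C\ell_{k+1}^{-3}\Sigma_{k+1}(X,\phi)$ for $1\le|\alpha|\le4$. Hence
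\[
 \vartheta:=\|\tilde\psi\|_{k,X}\le CL_k^{-3/2}(1+d(X)/\ell_k)\big(1+\kappa_{k+1}\Sigma_{k+1}(X,\phi)\big)^{1/2}.
\]
Let $b(X)=e^{\delta_k|X|}|K|_k(X)$. By neutrality, \eqref{eq:sharp} and Cauchy's estimate, the Taylor term of degree $i$ at $\psi$ is at most $b(X)\vartheta^i$. This gives the first bound in (2). Moreover,
\[
 |(K^\sharp-\Tay_nK)(X,\psi)|\le Cb(X)\,\vartheta^{n+1}e^{Q_k^\sharp(X,\phi)}.
\]
For $\vartheta\le\frac12$ this follows by summing the Taylor series at $\tilde\psi$. For $\vartheta>\frac12$ it follows by estimating $K^\sharp$ and $\Tay_nK$ separately. Therefore
\[
 |K^\sharp-\Tay_nK|_{k+1}(X)\le CL_k^{-3(n+1)/2}(1+d(X)/\ell_k)^3\,b(X).
\]
For $n=2$ the covering factor $CL_k^3$ now gives (2).

In (3), a small polymer that $(k+1)$-touches $(j,t)$ contains a site $(j',t')$ with $j'\in D'$, $|j-j'|\le6\ell_{k+1}$ and $|t-t'|\le\tau(X)$. These $j'$ are covered by $C\Theta$ balls of radius $\ell_k$. The spare factor $e^{-\delta_k\tau(X)}$ bounds the sum over $t'$ by $C/\delta_k$.
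\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ir}]
We choose $L$ large in terms of $s$ and $n_D$, and then $\eps$ small.

\emph{Step 1. The periodic flow.} Starting from $K^0_0=K^0$, define for $k<k_*$
\[
 F_k^0=\Tay_2K_k^0,\qquad K_{k+1}^0=(K_k^0)^\sharp-F_k^0+\cN_k(K_k^0,F_k^0).
\]
These activities are neutral, periodic and symmetric. By Lemma \ref{lem:lin}(2),
\[
 \|K_{k+1}^0\|_{k+1}\le CL_k^{-3/2}\|K_k^0\|_k+L_k^m\|K_k^0\|_k^2,
\]
so \eqref{eq:subpower} gives $\|K_k^0\|_k\le\eps/\ell_k$ by induction.

To continue the induction we must define $\Pi_{k+1}$. For small $X$ choose a site centre $x_X$ and put $e_p(x)=e^{ip\cdot(x-x_X)}-1$ on $X$. This makes sense for all $p\in\mathbb C^3$, because $d(X)<N/4$. For $u,u'\in\fh^\beta$ set
\[
 \langle u,\Pi_{k+1}(p)u'\rangle=-N^{-3}\sum_{X\text{ small}}\rD^2(K_k^0)^\sharp(X,0)\big[e_{-p}\sfc^{1/2}u,\ e_p\sfc^{1/2}u'\big].
\]
If $|p|\le3/\ell_{k+1}$, then $\|e_p\|_{k,X}\le C|p|h_k^{-1}(1+d(X)/\ell_k)$. A polymer contributes to the entry $tt'$ only if it meets both times. A time slice is covered by $CN^3\ell_k^{-3}$ cubes of side $\ell_k$. Hence the left-hand side of \eqref{eq:Pi} for $i=k+1$ is at most
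\[
 C|p|^2h_k^{-2}\ell_k^{-3}\|K_k^0\|_k\le C\eps\ell_k^{-1}|p|^2\le2^{-k-2}|p|^2 .
\]

Now write $\cC_k=\Gamma_k+\chi_{k+1}\cC_k$. A field with covariance $\chi_{k+1}\cC_k$ contains only momenta $0<|p|<1$. On such fields, periodicity implies that the linear part of $\sum_XF_k^0(X)$ vanishes and that the quadratic part couples $p$ only to $-p$. The quadratic part is real by symmetry. By neutrality it equals $-\frac12\langle\phi,\mathsf P\phi\rangle_{L^2}$, where $\sfc^{1/2}\mathsf P(p)\sfc^{1/2}=\Pi_{k+1}(p)$. Multiplying the Gaussian measure by its exponential changes the covariance to
\begin{equation}\label{eq:tilt}
 (1+\chi_{k+1}\cC_k\mathsf P)^{-1}\chi_{k+1}\cC_k=\cC_{k+1},
\end{equation}
and multiplies the total mass by a positive constant.

\emph{Step 2. The general flow.} For any activity $K$ with $\|K\|_k<4\eps\ell_k^{-1/4}$ put
\[
 F=F_k^0+\Tay_0(K-K_k^0),\qquad \mathcal R_k(K)=K^\sharp-F+\cN_k(K,F).
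\]
By \eqref{eq:crude}, \eqref{eq:subpower} and Cauchy's estimate, the map $K\mapsto\cN_k(K,F)$ is defined on this ball. Its first derivative is at most $L_k^m\eps\ell_k^{-1/4}\le L_k^{-7}$, and its second derivative is at most $L_k^m$. By \eqref{eq:step} and \eqref{eq:tilt},
\begin{equation}\label{eq:iterate}
 \E_{\cC_k}\Xi_k(K)=c_k'\,e^{\sum_X\Tay_0K(X)}\,\E_{\cC_{k+1}}\Xi_{k+1}(\mathcal R_k(K)),
\end{equation}
with $c_k'>0$ independent of $K$. All integrals converge absolutely, since $e^{Q_k}$ is $\cC_k$-integrable by the proof of Lemma \ref{lem:reg}.

Let $K_0\in\mathcal K$ and $K_{k+1}=\mathcal R_k(K_k)$. By locality, $K_k-K_k^0$ vanishes on polymers not visiting $D$. Lemma \ref{lem:lin}(3) shows that each step multiplies its norm by at most $Cn_D\delta_k^{-1}L_k^{-1/2}+L_k^{-7}\le L_k^{-1/4}$. Hence $\|K_k\|_k\le3\eps\ell_k^{-1/4}$ for all $k\le k_*$.

The finitely many maps $\mathcal R_k$ are Lipschitz with constants independent of $\beta$. So the flow is also defined for every $K_0$ within distance $1/C_N$ of $\mathcal K$. Part (1) follows from \eqref{eq:iterate} and Proposition \ref{prop:step}, with
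\[
 \Phi(X;K_0)=\sum_{k<k_*}\Tay_0K_k(X)+\Psi(X;K_{k_*}).
\]

\emph{Step 3. Second differences.} Let $r=|j_1-j_2|$ and $0<\eta<1$. Constants may now depend on $\eta$ and $n_D$. Each of the four first differences of the flows $K_k^{\nu_1\nu_2}$ lives on polymers visiting one point. By Lemma \ref{lem:lin}(3), their norms are at most
\[
 \omega_k:=2\eps\prod_{i<k}C\delta_i^{-1}L_i^{-3/2},\qquad\text{and}\qquad L_k^m\omega_k^2\le C\ell_{k+1}^{-3+\eta}.
\]
The second difference $\Delta_k$ lives on polymers visiting both points, and these are not small if $\ell_{k+1}<r$. We estimate the second difference of $\cN_k$ along the bilinear interpolation of the four activities. Using Lemma \ref{lem:lin}(1) and (3), we obtain
\[
 \|\Delta_{k+1}\|_{k+1}\le q_k\|\Delta_k\|_k+L_k^m\omega_k^2,\qquad
 q_k=\begin{cases}L_k^{-4}&\text{if }\ell_{k+1}<r,\\ L_k^{-1}&\text{otherwise.}\end{cases}
\]
Let $k_r$ be the largest $k$ with $\ell_k<r/2$, or $0$ if there is none. Then $k_r\le k_*$, and the recursion gives
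\[
 \|\Delta_{k_r}\|_{k_r}\le C\ell_{k_r}^{-3+\eta},\qquad \|\Delta_k\|_k\le C\ell_{k_r}^{-2+\eta}\ell_k^{-1}\quad(k\ge k_r).
\]
Since $\Tay_0\Delta_k=0$ for $k<k_r$, the sum in part (2) is at most
\[
 \sum_{k=k_r}^{k_*}L_k^m\big(\|\Delta_k\|_k+\omega_k^2\big)\le C\ell_{k_r}^{-3+2\eta}.
\]
By \eqref{eq:subpower}, $\ell_{k_r}\ge(1+r)^{1-\eta}/C$. As $\eta$ was arbitrary, part (2) follows.
\end{proof}

\subsection{Proof of the polymer representation}\label{sec:paths}
In this section $o(1)$ refers to $R\to\infty$, uniformly in $N$ and $Y$. Put $R_s=sR$ and $\varrho_R=R^{-3}\varrho(\cdot/R)$. By Newton's theorem, $v=|x|^{-1}-\varrho_R*|x|^{-1}$ is supported in $B_{R_s}(0)$ and satisfies
\begin{equation}\label{eq:v}
 \max(0,|x|^{-1}-C/R)\le v\le|x|^{-1},\qquad|\nabla v|\le|x|^{-2}.
\end{equation}
On $\T$ we have $G=v+G_R-\bar v$, where $G_R=G*\varrho_R$ and $\bar v=|\T|^{-1}\int v\le C/R$.

Consider two electrons in the ball $B_{8R_s}(y)$ around a nucleus, with Dirichlet conditions and with $v$ in place of the Coulomb potential. Let $e_R$ be their ground state energy. The helium atom has a simple isolated ground state, which is a positive function times the spin singlet. By \eqref{eq:v} and the min-max principle, $e_R$ converges to the helium energy. For large $R$ it is simple, with a gap of at least some $g_0>0$. Let $P_j$ be the projection in $\mathcal F_j$ onto the product of these ground states over the nuclei in $\Omega_j$. It has rank one and a real kernel, and its range has an even particle number.

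Fix $\mu=-\frac45$. For $I\subset\Lambda$ let $\Omega_I=\bigcup_{j\in I}\Omega_j$ and $Y_I=Y\cap\Omega_I$. For $n$ electrons put $\cT=-\frac12\sum\Delta_{x_i}$ and
\[
 V_I=\sum_{i<i'}v(x_i-x_{i'})-2\sum_i\sum_{y\in Y_I}v(x_i-y)-\mu n-(e_R-2\mu)|Y_I| .
\]
On the Fock space of $\T$ define
\[
 \bH=\cT+V_\Lambda+\frac12\iint G_R(x-x')\,q(dx)\,q(dx'),\qquad q=2\sum_{y\in Y}\delta_y-\sum_i\delta_{x_i}.
\]
Its restriction to $n$ electrons is
\begin{equation}\label{eq:HH}
 H_n(Y)+\tfrac12\bar v\,(n-2M)^2+c'n+c''M,
\end{equation}
where $c',c''$ do not depend on $n$ or $Y$.

To measure responses we allow up to two \emph{probes}. A probe in the cell $j$ has a complex parameter $z$ and is of one of the following types.
\begin{itemize}
\item[(P1)] For a nucleus $y\in\Omega_j$ and $0<|u|\le1$, the measure $\delta_y$ is replaced by $\delta_y+z|u|^{-1}(\delta_{y+u}-\delta_y)$, both in $q$ and in the attraction in $V_I$.
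\item[(P2)] The term $z\sum_iW(x_i)$ is added to $V_I$ if $j\in I$. Here $W$ is real and supported in $\Omega_j$, and $|W|\le1$.
\item[(P3)] The factor $1+zA$ is inserted at time $0$ in the traces below. Here $A$ is an observable in $\Omega_j$ with $\|A\|\le1$.
\end{itemize}
We call (P1) with $z=|u|$, and (P2) with real $z$, \emph{physical}. The former moves the nucleus to $y+u$.

\subsubsection*{Energy estimates}
For a configuration of electrons, let $\iota_j=0$ if each ball $B_{4R_s}(y)$, $y\in Y\cap\Omega_j$, contains exactly two electrons and no other electron is within distance $4R_s$ of $\Omega_j$. Let $\iota_j=1$ otherwise.

\begin{lemma}\label{lem:energy}
There exist $\sigma,\sigma',z_*>0$ and $\mathsf q>1$, depending only on $s$, such that for large $R$, all $I$ and $n$, and all probe parameters $|z|\le z_*$,
\[
 \mathsf q^{-1}\cT+\re V_I-\sigma\sum_{j\in I}\iota_j\ \ge\ \sigma'n-\frac\sigma2|I|
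\]
on $L^2(\T^n)$, without any symmetry constraint.
\end{lemma}

\begin{proof}
\emph{Step 1. One atom.} Let $e(n)$ be the lowest energy of $n$ electrons around a nucleus of charge two in $\R^3$, without symmetry constraint. Then $e(0)=0$ and $e(1)=-2$. Also $e(2)$ is the helium energy, and the standard product trial function gives $e(2)\le-(27/16)^2$.

For a lower bound we use Bazley's method \cite{Bazley}. Let $\pi_i$ be the projection onto the hydrogenic ground state $\varphi$ in the variable $x_i$. Then $-\frac12\Delta_{x_i}-2/|x_i|\ge-\frac12-\frac32\pi_i$. The expectation of $|x_1-x_2|$ in $\varphi\otimes\varphi$ is $35/32$, so Cauchy--Schwarz gives $|x_i-x_{i'}|^{-1}\ge\frac{32}{35}\pi_i\pi_{i'}$. Hence
\[
 e(n)\ge-\frac n2+\min_{l\in\mathbb N_0}\Big(-\frac32l+\frac{16}{35}l(l-1)\Big)=-\frac n2-\frac{73}{35}.
\]
We have $e(2)-2\mu\le-1.247$, $e(1)-\mu=-1.2$, and $e(n)-\mu n\ge0.3n-2.086$ for $n\geq3$. It follows that $e(n)-\mu n\ge e(2)-2\mu+|n-2|/25$ for all $n$.

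Let $\tilde e(n)$ be defined with $v$ in place of the Coulomb potential. For $n\le20$, \eqref{eq:v} gives $\tilde e(n)\ge e(n)-o(1)$. For $n\ge20$ we average over all subsets of twenty electrons and use $v\ge0$. This gives $\tilde e(n)\ge n\,\tilde e(20)/20\ge-0.7n$. Thus, uniformly in $n$,
\begin{equation}\label{eq:atom}
 \tilde e(n)-\mu n\ge e_R-2\mu+\tfrac1{25}|n-2|-o(1).
\end{equation}

\emph{Step 2. Localisation.} We first omit the probes. Choose a one-body partition of unity $\theta_0^2+\sum_{y\in Y_I}\theta_y^2=1$, where $\theta_y$ equals $1$ on $B_{2R_s}(y)$ and is supported in $B_{4R_s}(y)$. Apply the IMS formula in each variable, at a cost $CnR^{-2}$. Consider a term in which $n_y$ electrons are assigned to $y$ and $n_0$ to $\theta_0$. The latter feel no attraction. Dropping the repulsion between different groups and using \eqref{eq:atom}, we bound $\cT+V_I$ on this term from below by
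\[
 \tfrac1{25}n_*-o(1)|I|,\qquad n_*=n_0+\sum_y|n_y-2| .
\]
Clearly $n_*\ge n-C|I|$. Also $n_*\ge\frac18\sum\iota_j$ on the support of the term, since a point is within $4R_s$ of at most eight cells. Let $\sigma=1/800$. For a sufficiently small fixed $\alpha>0$ and large $R$ we conclude that
\[
 \cT+V_I\ge2\sigma\sum_{j\in I}\iota_j+\alpha n-\frac\sigma2|I| .
\]
We also have $\frac12\cT+V_I\ge-Cn$. By \eqref{eq:v} and Hardy's inequality, the probe potentials are bounded in modulus by $C|z|(\cT+n)$ as forms, uniformly in $u$. A convex combination of the two lower bounds, with a small weight on the second, proves the lemma for small $z_*$.
\end{proof}

\subsubsection*{The field}
Let $T>0$ be the length of a time step. Let $\fh=\R\oplus L^2(0,T)$, and write its elements as $\psi=(\psi',\psi'')$. If $\mathsf w$ is a standard Brownian motion, then $(\mathsf w(T),\mathsf w)$ is a Gaussian vector in $\fh$. We scale the norm of $\fh$ so that its covariance $\sfc$ has trace one. For a single time component $\psi$ of a field and a Brownian path $x:[0,T]\to\T$, define the It\^o integral
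\[
 \cI(\psi,x)=\psi'\Big(\frac{x(T)}R\Big)-\frac1R\int_0^T\nabla\psi''\Big(\frac{x(r)}R,r\Big)\cdot dx(r)-\frac1{2R^2}\int_0^T\Delta\psi''\Big(\frac{x(r)}R,r\Big)\,dr .
\]
Let $\lambda=(4\pi/R)^{1/2}$. We define $U(\psi)$ on the Fock space by the Feynman--Kac formula \cite{Simon} for independent Brownian paths $x_1,\dots,x_n$, with the weight
\begin{equation}\label{eq:weight}
 \exp\Big(-\int_0^TV_\Lambda-i\lambda\sum_i\cI(\psi,x_i)\Big)\exp\Big(2i\lambda\sum_{y\in Y}\psi'(y/R)\Big).
\end{equation}
The second factor, which we call the nuclear factor, is modified by (P1) in the same way as $q$.

If $\psi''(\cdot,r)=\int_0^r\varphi$ and $\psi'=\int_0^T\varphi$ for a smooth function $\varphi$ of space and time, It\^o's formula gives $\cI(\psi,x)=\int_0^T\varphi(x(r)/R,r)\,dr$. The field with covariance $\cC_0$ is a limit of such fields. In the limit $\varphi$ is white in time, and $\lambda\varphi(\cdot/R)$ has spatial covariance $G_R$. Gaussian integration and dominated convergence therefore give, with no probes or with physical probes,
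\begin{equation}\label{eq:HS}
 e^{-T\bH}=\E_{\cC_0}U(\phi_t).
\end{equation}

Given the paths, call the cell $j$ \emph{regular} if the paths that meet $\Omega_j$ consist of exactly two for each nucleus $y\in\Omega_j$, both staying in $B_{8R_s}(y)$. These paths do not interact through $v$ with anything outside their ball. Summing over the set $I$ of irregular cells, we obtain
\begin{equation}\label{eq:split}
 U(\psi)=\sum_{I\subset\Lambda}U_I(\psi)\prod_{j\notin I}u_j(\psi).
\end{equation}
Here $U_I$ acts on the Fock space of $\Omega_I$. It is given by \eqref{eq:weight} with $V_I$ and $Y_I$, restricted to paths that stay in $\Omega_I$ and make every cell of $I$ irregular. The operator $u_j$ on $\mathcal F_j$ is defined in the same way by the paths that make $j$ regular. All these operators conserve the particle number, so those belonging to disjoint regions commute. A probe (P3) multiplies $u_j$, and $U_I$ for $j\in I$, from the left by $1+zA$.

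Let $\Sigma(I,\phi)=\sum_{1\le|\alpha|\le6}\int_{\Omega_I/R}|\partial^\alpha\phi|^2$.

\begin{lemma}\label{lem:slab}
For every $\eps_1>0$ there exist $T,z_0,R_0>0$ such that the following holds for $R\ge R_0$ and probe parameters $|z|\le z_0$. If $\phi$ is real and $f$ has $C^4$ norm at most $h_0$ on the cells concerned, then
\[
 \|U_I(\phi+f)\|\le\eps_1^{|I|}e^{\kappa\Sigma(I,\phi)},\qquad\|u_j(\phi+f)-P_j\|\le\eps_1e^{\kappa\Sigma(j,\phi)}.
\]
The same bounds hold for the Hilbert--Schmidt norms with an extra factor $C_N$. The operators are holomorphic in the field and in the probe parameters.
\end{lemma}

\begin{proof}
We fix $T$ first, then $z_0$, and let $R\to\infty$ last. Probes of type (P3) cost a bounded factor, which we suppress.

\emph{Step 1. One path.} Let $\nu$ be the number of successive displacements of size $2R_s$ that a path makes during $[0,T]$. By the strong Markov property, $\mathbb P(\nu\ge l)\le o(1)^l$. Hence $\E e^{c\nu}\to1$ for every fixed $c$. The path meets at most $8(1+\nu)$ cells.

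Let $f$ be real with $C^4$ norm at most $h\le R^{1/4}$ on the cells of $I$. Sobolev's inequality gives $\int_0^T\sup_{\rm cell}|\partial^\alpha f''(\cdot,r)|^2dr\le C_Th^2$ for $|\alpha|\le2$. Up to the exit from $\Omega_I$, the quadratic variation of the stochastic integral in $\cI(f,x)$ is therefore at most $C_Th^2(1+\nu)$. The other two terms are at most $C_Th(1+\nu)$. We set $\cI=0$ on paths that leave $\Omega_I$. A continuous martingale $\mathsf m$ starting at $0$ satisfies $\E e^{\mathsf m}\le(\E e^{2\langle\mathsf m\rangle})^{1/2}$, so $\E e^{|\cI|/h}\le C_T$. Since $\lambda h\to0$, the inequalities of Jensen and Cauchy--Schwarz give, for every fixed $c$,
\begin{equation}\label{eq:onepath}
 \sup_{x(0)}\E\exp\big(c\nu+c\lambda|\cI(f,x)|\big)\le1+o(1).
\end{equation}
For $\psi=\phi+f$ as in the lemma, the nuclear factor of the cell $j$ has modulus at most
\begin{equation}\label{eq:nuc}
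 \exp\big(C_T\lambda(h_0+\Sigma(j,\phi)^{1/2})\big)\le2e^{\kappa\Sigma(j,\phi)/2}.
\end{equation}

\emph{Step 2. Irregular cells.} A path with $\nu=0$ has diameter at most $4R_s$. Thus a cell is regular if $\iota_j=0$ at some instant and no path with $\nu\ge1$ meets it. On the paths defining $U_I$ we therefore have
\[
 \sum_{j\in I}\int_0^T\iota_j+16T\sum_i\nu_i\ge T|I| .
\]
So the first factor of the weight is bounded in modulus by $e^{-\sigma T|I|}\mathsf A\mathsf B$, where
\[
 \mathsf A=\exp\Big(-\int_0^T\Big(\re V_I-\sigma\sum_{j\in I}\iota_j\Big)\Big),\qquad
 \mathsf B=\prod_ie^{16\sigma T\nu_i+\lambda|\cI(\im f,x_i)|}.
\]
Let $\mathsf q'$ be conjugate to $\mathsf q$. For $0\le w\in L^2(\T^n)$, H\"older's inequality in path space and then in $L^2(\T^n)$ gives
\[
 \big\|\E[\mathsf A\mathsf B\,w(x(T))]\big\|_2\le\big\|\E[\mathsf A^{\mathsf q}w(x(T))]\big\|_2^{1/\mathsf q}\,\big\|\E[\mathsf B^{\mathsf q'}w(x(T))]\big\|_2^{1/\mathsf q'}.
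\]
By Lemma \ref{lem:energy} and the Feynman--Kac formula, the first factor is at most $e^{-T\sigma'n+T\sigma|I|/2}\|w\|_2^{1/\mathsf q}$. By Cauchy--Schwarz and \eqref{eq:onepath}, the second is at most $(1+o(1))^n\|w\|_2^{1/\mathsf q'}$. This bound holds without symmetry constraint, hence also for fermions with spin. With \eqref{eq:nuc} we obtain $\|U_I\|\le(2e^{-\sigma T/2})^{|I|}e^{\kappa\Sigma(I,\phi)}$, which suffices for large $T$. The same integrable bounds give holomorphy.

\emph{Step 3. Regular cells.} These contain a bounded number of electrons, so the same argument gives $\|u_j\|\le C_Te^{\kappa\Sigma(j,\phi)/2}$. This proves the claim if $\Sigma(j,\phi)\ge R^{1/4}$.

Otherwise, note that $u_j$ is unchanged when a constant is added to the field, because the cell is neutral. We may thus assume that $\psi$ has $C^4$ norm at most $CR^{1/8}$ on the cell. By \eqref{eq:onepath}, $u_j$ is holomorphic and bounded by $C_T$ for $\|\psi\|_{C^4}<R^{1/4}$ and $|z|<z_*$. Hence it differs from its value at $\psi=0$, $z=0$ by at most $C_T(R^{-1/8}+z_0)$. That value differs from $P_j$ by at most $e^{-Tg_0}$.

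\emph{Step 4. Hilbert--Schmidt norms.} Since $v\ge0$ is bounded below near $0$, we have $\sum_{i<i'}v(x_i-x_{i'})\ge n^2/C_N-C_Nn$. Apart from the nuclear factor, the $n$-electron kernel is thus bounded by $C_N^{n+1}e^{-n^2/C_N}$ times a product of one-body Feynman--Kac kernels. Their weights have bounded second moments, by \eqref{eq:onepath} and because Coulomb potentials are in the Kato class. The heat kernel at time $T$ is bounded, so these kernels are square integrable by Cauchy--Schwarz. The sum over $n$ converges.
\end{proof}

\begin{proposition}\label{prop:rep}
For every $\eps>0$ there exist $T,z_0,R_0>0$ such that for $R\ge R_0$ and probe parameters $|z|\le z_0$
\[
 \Tr\prod_{t\in\Z_\beta}U(\phi_t)=\Xi_0(K+J,\phi),\qquad\|K\|_0\le\eps,\qquad\|J\|_0\le C_N2^{-\beta}.
\]
Both activities are holomorphic in the probe parameters, and $K$ is neutral. Their values at $X$ depend only on the motifs and probes in the cells that $X$ visits, and on a probe \textup{(P3)} in the cell $j$ only if $(j,0)\in X$. For the perfect crystal without probes, $K$ is periodic and symmetric.
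\end{proposition}

\begin{proof}
For $I\subset\Lambda$ put $P_I=\prod_{j\in I}P_j$ and
\[
 O_I=\sum_{I'\subset I}U_{I'}\prod_{j\in I\setminus I'}(u_j-P_j).
\]
By \eqref{eq:split}, $U=\sum_IO_IP_{\Lambda\setminus I}$. The trace is therefore the sum, over all sets $X$ of sites, of
\[
 \mathcal W(X)=\Tr\prod_tO_{X_t}(\phi_t)P_{\Lambda\setminus X_t}.
\]

\emph{Factorisation.} Call two sites linked if their distance is at most $5$ in space and at most $1$ in time. Let $X=X'\cup X''$ with no links between $X'$ and $X''$. Then $O_{X_t}=O_{X'_t}O_{X''_t}$, and we claim that $\mathcal W(X)=\mathcal W(X')\mathcal W(X'')$.

Write $\mathcal W(X)=\mathcal W(X)\mathcal W(\emptyset)$ as a trace over two copies of the system. Let $\mathsf s_j$ be the second quantised unitary that exchanges the two copies of the cell $j$. It is an even operator belonging to that cell. It acts trivially on the range of $P_j\otimes P_j$, because the range of $P_j$ has even particle number. Conjugating the $t$th factor by $\prod_{j\in X''_t}\mathsf s_j$ turns the trace into $\mathcal W(X')\mathcal W(X'')$. Between the factors $t$ and $t+1$ there remain only those $\mathsf s_j$ for which $j$ belongs to exactly one of $X''_t$, $X''_{t+1}$. Each of them stands next to $P_j\otimes P_j$ and can be removed. This proves the claim.

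\emph{The activities.} Let $\hat X=X\cup(X+(0,1))$. Two sets have no links precisely when their images under $X\mapsto\hat X$ are $0$-apart. Define $K(X')$ as the sum of $\mathcal W(X)$ over link-connected $X$ with $\hat X=X'$ that have an empty time slice. Define $J(X')$ as the corresponding sum over those without an empty slice. The stated identity follows.

An empty slice puts the rank one projection $P_\Lambda$ into the trace. In that case Lemma \ref{lem:slab} gives $|\mathcal W(X,\phi+f)|\le(2\eps_1)^{|X|}e^{Q_0(X,\phi)}$. Otherwise $|X|\ge\beta$, and the same bound holds with a factor $C_N$, by using Hilbert--Schmidt norms in two slices. There are at most $C^n$ link-connected sets of $n$ sites near a given site, and their weights in the norm are at most $C^n$. Both bounds follow for small $\eps_1$.

\emph{Neutrality.} Adding a constant $(c',c'')\in\fh$ to $\phi_t$ multiplies the $t$th factor of $\mathcal W(X)$ by $e^{i\lambda c'(2M-n)}$, where $n$ is the total number of electrons. All factors conserve $n$, and an empty slice forces $n=2M$. The same holds for complex constants. Finally, the complex conjugate of the kernel of $O_I(\phi)$ is that of $O_I(-\phi)$ when there are no probes. The remaining statements are clear from the construction.
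\end{proof}

\subsection{Proofs of the main results}\label{sec:final}
Adding the cells of two probes to $D$ gives a set that is thin with constant $n_D+2$. Let $\eps$ be given by Theorem \ref{thm:ir} for this constant. It does not depend on $\fh$, hence not on $T$, so we may choose $T,z_0,R_0$ by Proposition \ref{prop:rep}. Let $K^0$ be the activity of the perfect crystal. The activities $K$ of all configurations in $\cY(S,D)$, with or without probes, then belong to $\mathcal K$.

Write $\mathcal G(K)=\sum_X\Phi(X;K)$. By Theorem \ref{thm:ir}(1), $|\mathcal G|\le C_N\beta$ on a neighbourhood of $\mathcal K$ of size $1/C_N$. Hence $\mathcal G$ is Lipschitz with constant $C_N\beta$ on a smaller neighbourhood. With no probes or with physical probes, \eqref{eq:HS} and the independence of the $\phi_t$ give, for large $\beta$,
\begin{equation}\label{eq:trace}
 \Tr e^{-\beta T\bH}=\cZ(K+J)=c\,\exp\big(\mathcal G(K)+O(C_N\beta2^{-\beta})\big).
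\end{equation}
With two probes (P3), the same holds for $\Tr(1+z_1A_1)(1+z_2A_2)e^{-\beta T\bH}$.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We allow physical probes, for later use. The operator $e^{-T\bH}$ is Hilbert--Schmidt, so $\bH$ has an eigenbasis of vectors with definite particle number. Let $A$ be the projection onto one of them, with eigenvalue $E_A$, and put $\mathsf p=e^{-\beta TE_A}/\Tr e^{-\beta T\bH}$.

Insert $1+w_1A$ at time $0$ and $1+w_2A$ at time $\beta/2$. This multiplies the trace by $1+(w_1+w_2+w_1w_2)\mathsf p$. In the proof of Proposition \ref{prop:rep} it amounts to adding $w_iAU$ to $O_\Lambda$ in these two slices. The factorisation is unaffected, since a full slice is link-connected. The activity changes by at most $C_N(|w_1|+|w_2|)$ in norm, and it depends on $w_i$ only on polymers that contain the corresponding slice. So Theorem \ref{thm:ir}(1) applies for $|w_i|\le1/C_N$. By locality, $\partial_{w_1}\partial_{w_2}\Phi(X)$ vanishes unless $X$ contains both slices, in which case $\tau(X)=\beta/2$. Cauchy's estimate gives
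\[
 \mathsf p-\mathsf p^2=\partial_{w_1}\partial_{w_2}\log\cZ\big|_{w=0}\le C_Ne^{-\beta/2}.
\]
Let $\beta\to\infty$. For a ground state, $\mathsf p$ tends to the inverse multiplicity, so the ground state is simple. For any other eigenvector we obtain $E_A\ge\min\operatorname{spec}\bH+g$ with $g=1/(2T)$.

Suppose the ground state had $n\ne2M$ electrons. Take $A$ to be its projection, $w_2=0$, and $w_1>0$ small and fixed. Since an empty slice forces $n=2M$, the insertion changes $\mathcal W(X)$ only if $X$ has no empty slice. Hence $\log(1+w_1\mathsf p)=O(C_N\beta2^{-\beta})$, which contradicts $\mathsf p\to1$.

By \eqref{eq:HH} this proves the statement on $H_{2M}(Y)$. It also shows that the left-hand side of \eqref{eq:chargegap} is at least $2g-\bar v$, which exceeds $g$ after enlarging $R_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Consider one modification in the cell $j_1$ and one in the cell $j_2$. Each is either a change of motif or a probe with parameter $z_i$. Let $\Delta\mathcal G$ be the second difference of $\mathcal G(K)$ under these modifications. Only polymers visiting $j_1$ contribute to it. Summing Theorem \ref{thm:ir}(2) over the sites $(j_1,t)$ gives
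\begin{equation}\label{eq:DG}
 |\Delta\mathcal G|\le C\beta(1+|j_1-j_2|)^{-3+\eta}.
\end{equation}
If the $i$th modification is a probe, then $\Delta\mathcal G$ is holomorphic in $|z_i|<z_0$ and vanishes at $z_i=0$. By the Schwarz lemma, \eqref{eq:DG} then holds with an additional factor $|z_i|/z_0$ for each probe.

Suppose all probes are physical. The constant $c$ in \eqref{eq:trace} is the same for the four systems. The ground states of $\bH$ are neutral, so the terms in \eqref{eq:HH} other than $H_{2M}$ are linear in $M$ and cancel in the second difference. Hence $-(\beta T)^{-1}\re\Delta\mathcal G$ converges, as $\beta\to\infty$, to the second difference of the neutral ground state energies.

Two changes of motif give \eqref{eq:second}. Two probes (P1) give \eqref{eq:ifc}, after dividing by $|u_1||u_2|$ and letting $u_1,u_2\to0$.

For \eqref{eq:stab} we change one cell at a time, so we may assume $D'=\{j_1\}$. A probe (P1) in the cell $j_2=j$ gives the bound on each force, and a cell contains at most $C$ nuclei. A probe (P2) with $z\to0$ bounds $|\int W(\rho_Y-\rho_{Y'})|$, by first order perturbation theory. Taking the supremum over $W$ gives the bound on the density.

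Finally, take two probes (P3). Only polymers containing $(j_1,0)$ contribute, so \eqref{eq:DG} holds without the factor $\beta$. By \eqref{eq:trace} and Cauchy's estimate, $\partial_{z_1}\partial_{z_2}\mathcal G(K)$ at $z=0$ converges to $\langle A_1A_2\rangle_Y-\langle A_1\rangle_Y\langle A_2\rangle_Y$ as $\beta\to\infty$. This proves \eqref{eq:corr}.
\end{proof}

\subsection{Proofs of Applications}\label{sec:proofapp}

\begin{proof}[Proof of Corollary \ref{cor:env}]
A ball of radius $\ell\geq1$ contains at most $27n_D\ell$ points of $D$. Summing over dyadic shells gives
\begin{equation}\label{eq:shell}
 \sum_{j'\in D,\ |j-j'|>r}|j-j'|^{-3+\eta}\le Cr^{-2+\eta}.
\end{equation}
Both claims now follow from \eqref{eq:stab}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:site}]
Order the set $D$. Let $Y^{\le j}$ agree with $Y$ in the cells of $D$ up to and including $j$, and with $Y^{\rm per}$ elsewhere. Define $Y^{<j}$ in the same way with $j$ excluded. Put $\mathcal E_j(Y)=E(Y^{\le j})-E(Y^{<j})$, with $E(\emptyset)=0$; the proof of \eqref{eq:second} covers this case too. These terms sum to $E(Y)-E(Y^{\rm per})$. Changing the cell $j'\ne j$ either leaves $\mathcal E_j$ unchanged or changes it by a second difference of the form \eqref{eq:second}. The claim follows from \eqref{eq:shell}.
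\end{proof}

\end{document}
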